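\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\H{\mathbb{H}}
\def\B{\mathbb{B}}
\def\bP{\mathbf{P}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\hf{\hat{f}}
\def\eps{\varepsilon}
\def\Up{\Upsilon}
\def\sz{\mathsf{s}}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\osc}{osc}

\title{On the modulus of continuity of the SLE$_8$ trace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the modulus of continuity of SLE$_8$ in the half-plane capacity parametrization. Multiplied by $(\log 1/\delta)^{1/4}$, it converges in law to a Fr\'echet variable times the square root of the area of the hull. Its almost sure upper functions are characterized by an integral test, and no exact modulus in the sense of L\'evy exists. The limit law comes from a Poisson limit theorem for the regions that the curve fills in very short time. The proofs work directly with the Loewner equation.
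\end{abstract}

\section{Introduction}

For $\kappa\ne8$ the SLE$_\kappa$ trace, parametrized by half-plane capacity, is H\"older continuous, and the optimal exponent is known \cite{RS05,Lind08,JVL11}. Friz and Tran \cite{FT17} derived this exponent and the optimal $p$-variation from a single Besov estimate. These results rest on moments of the derivative of the inverse flow, and they stop at $\kappa=8$, where the exponent vanishes. An analytic treatment of this case, by way of a logarithmic modulus, is proposed in \cite{FT17}.

The SLE$_8$ trace $\gamma$ was constructed from the uniform spanning tree in \cite{LSW04}, and from the Gaussian free field in \cite{AM22}. Derivative estimates at $\kappa=8$ were studied in the preprint \cite{Pre07} and by Alvisio and Lawler \cite{AL14}, who conjectured a logarithmic modulus. Write
\[
\omega_T(\delta)=\sup\{|\gamma(t)-\gamma(s)|:\ 0\le s\le t\le T,\ t-s\le\delta\}.
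\]
Using Liouville quantum gravity, Kavvadias, Miller and Schoug \cite{KMS21} proved that a.s.
\[
\omega_T(\delta)=(\log 1/\delta)^{-1/4+o(1)} .
\]

We identify what the $o(1)$ hides, both in law and almost surely. Let $K_t$ be the hull at time $t$, let $|\cdot|$ denote area, and let $\mathfrak a_T(\delta)$ be the supremum of $|K_t\setminus K_s|$ over the same pairs $s,t$.

\begin{thm}\label{thm:law}
There is a constant $c_*\in(0,\infty)$ such that for every $T>0$, as $\delta\downarrow0$,
\[
(\log1/\delta)^{1/4}\,\omega_T(\delta)\Longrightarrow c_*\sqrt{\frac{|K_T|}{\mathbf e}},
\qquad
(\log1/\delta)^{1/2}\,\mathfrak a_T(\delta)\Longrightarrow \frac{|K_T|}{2\sqrt\pi\,\mathbf e}.
\]
In each statement $\mathbf e$ is a standard exponential variable independent of $\gamma$, and the convergence is stable, that is, it holds jointly with any measurable function of $\gamma$.
\end{thm}

\begin{thm}\label{thm:test}
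Let $T>0$ and let $\varphi:(0,1/2]\to(0,\infty)$ be nondecreasing. Almost surely,
\[
\limsup_{\delta\downarrow0}\frac{\omega_T(\delta)}{\varphi(\delta)}=0\ \text{ or }\ \infty
\qquad\text{according as}\qquad
\int_0^{1/2}\frac{d\delta}{\delta\,(\log1/\delta)^{3/2}\,\varphi(\delta)^2}<\infty\ \text{ or }=\infty .
\]
\end{thm}

\begin{corollary}\label{cor:main}
Almost surely $\liminf_{\delta\downarrow0}(\log1/\delta)^{1/4}\omega_T(\delta)=0$. The bound
\[
\omega_T(\delta)=O\big((\log1/\delta)^{-1/4}(\log\log1/\delta)^\beta\big)
\]
holds a.s.\ for $\beta>1/2$ and fails a.s.\ for $\beta\le1/2$. For no nondecreasing $\varphi$ is $\limsup\omega_T/\varphi$ positive and finite.
\end{corollary}

Theorem \ref{thm:law} follows from a description of all large increments, stated as Theorem \ref{thm:poisson}. Given the curve, they form in the limit a Poisson process whose intensity in time is the area measure $d|K_t|$.

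\medskip
Here are the basic ideas. Seen from a fixed point $z$, and on the clock $-\log\Imag g_t(z)$, SLE$_8$ is encoded by a one-dimensional Brownian motion. The conformal radius at $z$ decays essentially only while this motion is near $0$. An excursion of length $\frac12\log1/\delta$ therefore traps $z$ in a nearly closed bubble, which is then filled in time about $\delta$. On a given scale $r$ such an excursion has probability of order $(\log1/\delta)^{-1/2}$, and there are $r^{-2}$ places to try. This accounts for the exponent $1/4$, in agreement with the picture in \cite{KMS21}.

To go beyond the exponent one has to exclude long thin increments without losing any unbounded factor. Our main tool for this is an explicit supermartingale for two points (Lemma \ref{lem:super}), which charges for thinness and for the long excursion at once. It leads to a tail bound of the correct order in Section \ref{sec:tail}. That section does not assume that the trace exists, so it also recovers the existence theorem analytically. Excursion theory then gives the Poisson limit and the integral test.

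The one-point coordinates below are standard, see \cite{RS05,Law05,AL14}. The use of the forward flow of a grid of points to prove regularity is taken from Yuan \cite{Yu21}.

\section{Estimates for the forward flow}

Let $U/\sqrt8$ be a standard Brownian motion with filtration $(\cF_t)$, and let $\partial_tg_t(z)=2/(g_t(z)-U_t)$, $g_0(z)=z\in\H$, up to the lifetime $T_z$. Put
\[
K_t=\{z:T_z\le t\},\quad H_t=\H\setminus K_t,\quad K_{s,t}=K_t\setminus K_s,\quad D_\rho=\{w\in\H:|w|\le\rho\},
\]
\[
Z_t=X_t+iY_t=g_t-U_t,\qquad \hf_t=Z_t^{-1},\qquad \Up_t=Y_t/|g_t'| .
\]
Thus $\Up_t(z)$ is half the conformal radius of $H_t$ at $z$. It is also the ratio of Euclidean to hyperbolic length there. We fix $T$ and a radius $M\ge1$, and constants $c,C$ may depend on them. The following facts are standard \cite[Chapters 3 and 4]{Law05}.
\begin{itemize}
\item[(F1)] If $\max(\sqrt{t-s},\sup_{[s,t]}|U-U_s|)\le\rho$, then $Z_s(K_{s,t})\subset D_{4\rho}$, and $|Z_t-Z_s|\le13\rho$ on $H_t$.
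\item[(F2)] $T_z-t\ge Y_t(z)^2/4$.
\item[(F3)] (Koebe) There is $c_0\in(0,1/4)$ such that if $|w-z|\le c_0\Up_t(z)$, then $w$ is within hyperbolic distance $1$ of $z$ in $H_t$, and the values of $Y_t$, $|Z_t|$, $\Up_t$ at $w$ and at $z$ agree up to a factor $2$.
\end{itemize}

For fixed $z$ define the \emph{depth} $u=-\log Y$, and set $A=-\log\Up$, $\sinh\xi=X/Y$ and $1/Z=p-iq$. It\^o's formula gives
\begin{equation}\label{e:ito}
du=\frac{2\,dt}{|Z|^2},\quad dA=4q^2dt=2\sech^2\xi\,du,\quad d\xi=-\frac{dU}{|Z|},\quad d\log\cosh\xi=-p\,dU+dA .
\end{equation}
Let $t(u)$ be the time at which depth $u$ is reached, and write $\xi(u),\Up(u)$ for the values at that time. Then $\xi(u)/2$, $u_0\le u<\infty$, is a standard Brownian motion. Conversely, any continuous path $\xi(\cdot)$ determines a Loewner chain through $Z=e^{-u}(\sinh\xi+i)$, $dt=\frac12|Z|^2du$ and $dU=X\,du-dX$. These formulas give
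\begin{equation}\label{e:osc}
\max\Big(\sqrt{T_z-t(v)},\ \osc_{[t(v),T_z]}U\Big)\le Ce^{-v}\,\Xi(v),\qquad \Xi(v):=\sup_{u\ge v}e^{-(u-v)/2}\cosh\xi(u),
\end{equation}
and the same bound holds for a finite range of depths.

\begin{lemma}\label{lem:angle}
Let $\sigma=\inf\{t:\Up_t(z)\le\rho\}$. Then $\E|\xi_\sigma|\le C+|\xi_0|$. If $\Imag z\ge e\rho$, then $\E|\xi_\sigma|\le C$.
\end{lemma}

\begin{proof}
On the clock $A$, the process $\tanh\xi$ has generator $\partial_x(1-x^2)\partial_x$, so it is the height of a Brownian motion on the sphere. Its transition density is bounded at times $\ge1$, and $\tanh^{-1}$ is integrable. At times $\le1$, use the local martingale $\log\cosh\xi-(A-A_0)\ge-1$.
\end{proof}

Primes refer to a second point $z'$. Put
\[
R=\log|Z/Z'|,\qquad G=\log\frac{|Z-\overline{Z'}|^2}{4YY'} .
\]
If $d$ is the hyperbolic distance from $z$ to $z'$ in $H_t$, then $G=2\log\cosh(d/2)\in[d-2,d]$.

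\begin{lemma}\label{lem:super}
Let $\mu\in(0,1]$, let $\sigma$ be a stopping time, and for $t\ge\sigma$ set
\[
\psi_t=1-\exp\big(-\mu(24+\log\cosh\xi_t)-2\mu^2(u_t-u_\sigma)\big).
\]
As long as they are defined,
\[
\psi\,\Up\qquad\text{and}\qquad\Phi=\psi\,\Up\,\Up'\,e^{G/64}(\cosh R)^{-1/16}
\]
are positive local supermartingales.
\end{lemma}

\begin{proof}
By \eqref{e:ito},
\[
d\psi/\psi=\beta\big(-p\,dU+(1+\mu)\,dA\big),\qquad \beta=\mu(1-\psi)/\psi\in(0,1/24].
\]
Since $d\Up/\Up=-dA$, the first claim follows. Now let
\[
P=(p-p')^2,\qquad Q=(|Z|^{-2}+|Z'|^{-2})\tanh^2R,
\]
so that $P\tanh^2R\le2Q$ and $P\le 2Q+P\sech^2R$. From $\log|Z|=\log\cosh\xi-u$ and the Loewner equation,
\begin{align*}
dR&=-(p-p')\,dU+2(|Z|^{-2}+|Z'|^{-2})\tanh R\,dt+dA-dA',\\
dG&=2|1/Z-1/Z'|^2dt\le 2P\,dt+\tfrac12(dA+dA').
\end{align*}
Let $\alpha=1/16$. Apart from terms in $dA$ and $dA'$, the relative drift of $\psi(\cosh R)^{-\alpha}$ is $\alpha\,dt$ times
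\begin{align*}
&-2Q+4\alpha P\tanh^2R-4P\sech^2R-8\beta p(p-p')\tanh R\\
&\qquad\le-\tfrac32Q-4P\sech^2R+\tfrac16(Q+P)\ \le\ -Q-3P\sech^2R\ \le\ -\tfrac12P .
\end{align*}
This absorbs the term $P\,dt/32$ coming from $e^{G/64}$. The remaining terms are at most $(\frac1{12}+\frac1{16}+\frac1{128})(dA+dA')$, and the factor $\Up\Up'$ absorbs them.
\end{proof}

Note that $\psi_\sigma\le\mu(24+|\xi_\sigma|)$, and that $\psi_t\ge1/2$ once $u_t-u_\sigma\ge\mu^{-2}$. Let $b,v\ge1$ and let $\sigma$ be the first time that $\Up\le b\rho$. The maximal inequality and Lemma \ref{lem:angle} give
\begin{equation}\label{e:gain}
\P\big(\exists t\ge\sigma:\ \Up_t\ge\rho,\ u_t-u_\sigma\ge v\big)\le Cb\,(1+|\xi_0|)\,v^{-1/2}.
\end{equation}
The term $|\xi_0|$ can be dropped if $\Imag z\ge eb\rho$.

\section{Tail estimates for SLE$_8$ increments}\label{sec:tail}

In this section we do not assume that the trace exists, and we define $\omega_T(\delta)$ with $\diam K_{s,t}$ in place of $|\gamma(t)-\gamma(s)|$. The two definitions agree, see Section \ref{sec:point}. From now on
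\[
L=\tfrac12\log1/\delta .
\]
Let $\cG_\rho$ be the set of $w\in c_0\rho\mathbb Z^2\cap D_{4M}$ with $\Imag w\ge\rho/2$. As $|\xi_0(w)|\le\log(8M/\Imag w)$,
\begin{equation}\label{e:grid}
\sum_{w\in\cG_\rho}(1+|\xi_0(w)|)\le C\rho^{-2}.
\end{equation}

\begin{lemma}\label{lem:fat}
For $\rho>0$ and $v\ge1$,
\[
\P\big(\exists z\in D_M,\ t<T_z:\ \Up_t(z)\ge\rho,\ u_t(z)\ge v\big)\le C\rho^{-2}v^{-1/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $v$ is large and $v^{-1/4}\le\rho\le M$. Let $v_k=\frac v2(1+\frac1{k+1})$, and let $E_k$ be the event in question with parameters $2^k\rho$ and $v_k$. It is empty when $2^k\rho>M$.

On $E_k\setminus E_{k+1}$ take a pair $(z,t)$ realizing $E_k$, and a nearest point $w\in\cG_{2^k\rho}$. Then (F3) applies at all times up to $t$. Let $\sigma$ be the first time that $\Up(w)\le2^{k+2}\rho$. As $E_{k+1}$ fails, $\sigma\le t$ and $u_\sigma(z)<v_{k+1}$; for $\sigma=0$ the latter holds because $u_0(z)\le\log1/\rho$. So $w$ gains depth at least $v_k-v_{k+1}-2\ge cv/(k+1)^2$ after time $\sigma$, while $\Up(w)\ge2^{k-1}\rho$. By \eqref{e:gain} and \eqref{e:grid},
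\[
\P(E_k\setminus E_{k+1})\le C(k+1)4^{-k}\rho^{-2}v^{-1/2}.
\]
Sum over $k$.
\end{proof}

To use $\Phi$ we need a time at which $R$ is bounded.

\begin{lemma}\label{lem:sep}
For $\eps\in(0,1/2]$ there is $N<\infty$ such that the following holds with probability $1-O(\delta)$. For all $s\in[\delta^{1-\eps},T]$ and $z,z'\in K_{s,s+\delta}$ there is $t\in[s-\delta^{1-\eps},s]$ with
\[
|Z_t|,|Z_t'|\le e^{-(1-\eps)L},\qquad|R_t|\le N .
\]
\end{lemma}

\begin{proof}
Let $\pi(\eta)$ be the probability that some $z\in H_1$ has $|Z_t(z)|\le\eta$ for all $t\le1$. We first show that $\pi(0+)=0$. Such a point lies in $D_\eta\cap\hf_1(D_\eta)$. By \cite[Theorem 5.2]{RS05}, which covers all $\kappa\ne4$, the map $\hf_1$ is a.s.\ H\"older continuous on bounded sets. Hence $\pi(0+)\le\P(\hf_1(0)=0)$. Now $\hf_1(iy)$ has the law at time $1$ of the solution of $d\check Z=-2\,dt/\check Z-dU$, $\check Z_0=iy$. So $\E[\hf_1(iy)^2]=4-y^2$, and by (F1) and dominated convergence $\E[\hf_1(0)^2]=4$. Thus $\pi(0+)<1$. Halving the time interval gives $\pi(\eta)\le\pi(\sqrt2\eta)^2$, so $\pi(0+)=0$.

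It suffices to treat all intervals $[s,s+\delta]\subset[t_0-2\delta,t_0]$, for a fixed $t_0\in\delta\mathbb N$, with failure probability $O(\delta^2)$. Let $\theta_k$ be the first $h$ with $\max(\sqrt h,|U_{t_0-h}-U_{t_0}|)=2^{-k}$. We use the values of $k$ with
\[
\delta^{1/2-\eps/4}\le2^{-k}\le\delta^{1/2-\eps/3},
\]
of which there are at least $c\eps L$. With probability $1-O(\delta^2)$ all these $\theta_k$ exceed $2\delta$.

Let $I_k=[t_0-\theta_k-\eta4^{-k},\,t_0-\theta_k]$. Call $k$ a success if $\theta_{k-1}>\theta_k+\eta4^{-k}$ and no trajectory $Z_t(w)$ stays in $D_{\eta'2^{-k}}$ throughout $I_k$. This event is determined by the reversed Brownian motion up to $\theta_{k-1}$. Given that motion up to $\theta_k$, its probability is as close to $1$ as we wish if $\eta$ and then $\eta'$ are small. We can therefore arrange that some $k$ succeeds with probability $1-O(\delta^2)$.

For this $k$, (F1) gives $|Z|,|Z'|\le16\cdot2^{-k}$ on $I_k$. If $|Z|=|Z'|$ somewhere in $I_k$, we are done. Otherwise one of the two is the smaller throughout $I_k$, and we take a time at which it exceeds $\eta'2^{-k}$.
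\end{proof}

\begin{prop}\label{prop:tail}
Let $\eps\in(0,1/2]$, $\Delta\in[1/L,1]$ and $J\ge4$. Outside an event of probability $C_\eps(2^{-J}\Delta^{-2}L^{-1/2}+\delta)$, the following holds. Whenever $s\le T$, $K_{s,s+\delta}\subset D_M$ and $\diam K_{s,s+\delta}>\Delta$, there are $t\in[s-\delta^{1-\eps},s]$ and $w\in H_t\cap D_{M+1}$ with
\[
\Up_t(w)\ge2^{-J}\Delta,\qquad u_t(w)\ge(1-\eps)L .
\]
In particular, for all $\Delta\in(0,1]$,
\begin{equation}\label{e:tail}
\P\big(\omega_T(\delta)>\Delta,\ K_{T+1}\subset D_M\big)\le C\Delta^{-2}L^{-1/2}.
\end{equation}
\end{prop}

\begin{proof}
By (F1) we may disregard $s<\delta^{1-\eps}$. By Lemma \ref{lem:fat} we may assume that no point of $D_{4M}$ ever has $\Up\ge2^J\Delta$ and $u\ge L/4$.

Take $z,z'\in K_{s,s+\delta}$ with $|z-z'|>\Delta$, and take $t$ from Lemma \ref{lem:sep}. Let $\Gamma$ be the initial piece of Euclidean length $\Delta$ of the hyperbolic geodesic from $z$ to $z'$ in $H_t$. Half-annuli centred at $0$ are hyperbolically convex. So all points of $\Gamma$ have depth at least $(1-\eps)L$, and any two of them have $|R_t|\le N$.

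Suppose that $\Up_t<2^{-J}\Delta$ on $\Gamma$. Let $\rho_j=2^{-j-1}\Delta$, and let $n_j$ be the hyperbolic length of the part of $\Gamma$ where $\Up_t\in[\rho_j,2\rho_j)$. Then $\sum_{j\ge J}2^{-j}n_j\ge1$, so $n_j\ge2^{j/2}$ for some $j\ge J$. By (F3) there are $w,w'\in\cG_{\rho_j}$ with $|w-w'|\le2\Delta$ for which
\begin{equation}\label{e:pair}
\Up_t,\Up_t'\in[\rho_j/2,4\rho_j],\qquad G_t\ge2^{j/2}-5,\qquad|R_t|\le N+2,\qquad u_t\ge L/2-1 .
\end{equation}

Fix $j,w,w'$, and start $\Phi$ at the first time $\sigma$ that $\Up(w)\le2^{j}\Delta/c_0$. Then $e^{G_\sigma}\le C2^{Cj}$. This follows from (F3) if $\sigma>0$, and from $\Imag w,\Imag w'\ge\rho_j/2$ if $\sigma=0$. Hence
\[
\E\Phi_\sigma\le C2^{Cj}\mu\,(1+|\xi_0(w)|)\,\Delta^2 .
\]
If $j\le\sqrt L$, then $u_\sigma\le L/4$ on our event, and we take $\mu=(L/5)^{-1/2}$. If $j>\sqrt L$, we take $\mu=1\le jL^{-1/2}$. In both cases \eqref{e:pair} forces $\psi_t\ge1/2$, and so $\Phi_t\ge c_\eps\rho_j^2\exp(2^{j/2}/64)$. Apply the maximal inequality, and sum over the $O(4^j)$ choices of $w'$ and then over $w$ by \eqref{e:grid}. The probability for a given $j$ is at most
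\[
C_\eps2^{Cj}\exp(-2^{j/2}/64)\,\Delta^{-2}L^{-1/2}.
\]
Summing over $j\ge J$ proves the first claim. With Lemma \ref{lem:fat} it gives \eqref{e:tail}, which is trivial for $\Delta<1/L$.
\end{proof}

\begin{corollary}[Existence of the trace; \cite{LSW04}]
SLE$_8$ is a.s.\ generated by a continuous curve.
\end{corollary}

\begin{proof}
By \eqref{e:tail} and monotonicity, $\omega_T(0+)=0$ a.s. So $K_{t,t+\delta}$ shrinks to a point $\gamma(t)$ as $\delta\downarrow0$, and $\gamma$ is continuous. For small $y$ and all $t\le T$, the hull $Z_t(K_{t,t+y^2})$ has capacity $2y^2$ and lies in $D_{y\log1/y}$. Capacity is at most a constant times diameter times height, so this hull has a point at hyperbolic distance $O(\log\log1/y)$ from $iy$. By Lemma \ref{lem:fat} and Borel--Cantelli, $\Up\le u^{-1/5}$ on bounded sets once $u$ is large. Integrating along the geodesic shows that $\hf_t(iy)\to\gamma(t)$. Existence and continuity of this limit imply the claim \cite[Theorem 4.1]{RS05}.
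\end{proof}

\section{The increment containing a given point}\label{sec:point}

Since $\xi$ is recurrent, $\Up_t(z)\to0$ as $t\uparrow T_z$, so each rational point $z$ is a.s.\ equal to $\gamma(T_z)$. Hence $K_t=\gamma[0,t]\cap\H$ and $\overline{K_{s,t}}=\gamma[s,t]$. We also use that $\gamma$ is transient \cite[Theorem 7.1 and the update in Section 7]{RS05}. It follows that $D_1\subset K_h$ for large $h$, and in fact
\begin{equation}\label{e:fill}
\P(D_1\not\subset K_h)\le Ch^{-c}.
\end{equation}
Indeed, let $\theta_k$ be the first time that $\max(\sqrt t,|U_t|)=m^k$, so $\theta_k\le m^{2k}$. By (F1), $Z_{\theta_k}(D_1\cap H_{\theta_k})\subset D_{14m^k}$. For large $m$ this set is swallowed before $\theta_{k+1}$ with conditional probability at least $1/2$.

For fixed $z$ and large $v$ put
\[
V(v)=\hf_{t(v)}\big(D_{\exp(-v+v^{2/3})}\big),\qquad K^z(v)=K_{T_z-e^{-2v},\,T_z+e^{-2v}},\qquad v^-=v-2v^{2/3}.
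\]

\begin{lemma}\label{lem:sand}
Let $z\in D_M$ and $\Imag z\ge v^{-2}$. With probability $1-O(\exp(-v^{1/4}))$,
\begin{gather}
|\xi(u)|\le\tfrac12\max(u,v)^{2/3}\ \text{ for all }u,\qquad T_z-t(v)\le e^{-2v^-},\label{e:xi}\\
K^z(v+2)\cup B(z,c_0\Up(v))\subset V(v)\subset K^z(v^-).\label{e:sand}
\end{gather}
\end{lemma}

\begin{proof}
The bound on $\xi$ is a Gaussian estimate. It gives $\Xi(v)\le\exp(v^{2/3}/2)$, and then \eqref{e:osc} bounds $T_z-t(v)$. The ball lies in $V(v)$ by (F3). By (F2), the time interval defining $K^z(v+2)$ starts after $t(v)$. The oscillation of $U$ is controlled by \eqref{e:osc} up to $T_z$ and by a Gaussian estimate afterwards, so (F1) gives $K^z(v+2)\subset V(v)$. For the last inclusion apply \eqref{e:fill} at time $t(v)$, with $h=\exp(2v^{2/3})$.
\end{proof}

Let $\tau_\ell$ be the inverse of the local time of $\xi/2$ at $0$, normalized as an occupation density. Define
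\[
F_\ell(w)=\hf_{t(\tau_\ell)}(e^{-\tau_\ell}w),\qquad \Up^\ell=|F_\ell'(i)|=\Up(\tau_\ell).
\]
Then $F_\ell(i)=z$ and $F_{\ell+n}=F_\ell\circ\tilde F_n$, where $\tilde F_n$ is an independent copy of the map $F_n$ for $z=i$. The process $\log(\Up^0/\Up^\ell)$ is a non-lattice subordinator with mean $2\int\sech^2(2x)\,dx=2$. So the time it spends in a unit interval is bounded in $L^2$, uniformly in the interval, and its overshoots are tight. The renewal theorem \cite{Ber96} gives, for $\chi\in C_c(0,\infty)$,
\begin{equation}\label{e:renewal}
\lim_{r\downarrow0}\E\int_0^\infty\chi(\Up^\ell/r)\,d\ell=\frac12\int_0^\infty\chi(y)\frac{dy}y .
\end{equation}
Let $\B$ be the hyperbolic disc of radius $1$ about $i$, and for $E\subset\H$ let $\|E\|=1+\sup_{w\in E}|w|$.

\begin{lemma}\label{lem:local}
Let $z=i$. For each $\rho$, $\diam F_\ell(D_\rho)\to0$ in probability as $\ell\to\infty$. For all small $\alpha>0$ there are $c,C$ such that every bounded set $E$ satisfies
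\[
\P(F_\ell(E)\not\subset\B)\le Ce^{-c\ell}\|E\|^\alpha .
\]
\end{lemma}

\begin{proof}
Let $t=t(\tau_\ell)$. For large $h=h(\rho)$ we have $F_\ell(D_\rho)\subset K_{t,t+hY_t^2}$ with conditional probability at least $1/2$ given $\cF_t$. The diameter of this increment tends to $0$ a.s., which proves the first claim.

By (F1) and \eqref{e:osc}, $\|F_m(E)\|\le e^{-\tau_m}\|E\|+C\Xi(0)$, and $\E\,\Xi(0)^\alpha<\infty$ for small $\alpha$. Let $\Psi(E)=\|E\|^\alpha1\{E\not\subset\B\}$. We claim that $\E\Psi(F_m(E))\le\Psi(E)/2$ for large $m$. If $E\subset\B$, this is the Schwarz lemma. Otherwise, choose $\rho$ with $\E(C\Xi(0))^\alpha\le\rho^\alpha/4$. If $\|E\|\ge\rho$, the claim holds once $\E e^{-\alpha\tau_m}\le1/4$. If $\|E\|<\rho$, it follows from the first part and dominated convergence. Now compose independent copies of $F_m$.
\end{proof}

Excursions of $\xi$ longer than $v$ occur at rate $\sqrt{2/(\pi v)}$ in local time. For $z=i$, let $\P_v$ be the law under which $\xi$ starts with such an excursion and the chain afterwards evolves as usual. Let $\Q$ be the law under which $\xi/2$ is a three-dimensional Bessel process with a random sign. Up to depth $v$, $\P_v$ has density $\sqrt{2\pi v}/|\xi(v)|$ with respect to $\Q$, by Imhof's relation \cite[Chapter XII]{RY99}. This density is bounded in $L^2(\Q)$, and up to any fixed depth $\P_v\to\Q$ in total variation. After depth $v$ the evolution under $\P_v$ is unconditioned.

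Let $A^*$ be the increase of $A$ up to depth $v$. Let $E^*$ be the half-disc of radius $C(\Xi(0)+\osc_{[T_i,T_i+1]}U)$, which contains $K_{T_i+1}$ and every $V(m)$, $m\geq 1$. Under $\Q$, the integral $\int_0^\infty\sech^2\xi\,du$ has all moments. So by Cauchy--Schwarz, for small $\alpha$,
\begin{equation}\label{e:mom}
\sup_{v\ge1}\E_v\big[(A^*)^2+\|E^*\|^\alpha\big]<\infty .
\end{equation}
The \emph{size} of a set $E$ is the pair $\sz(E)=(\diam E,|E|^{1/2})$.

\begin{lemma}\label{lem:shape}
Let $z=i$, and let $\tilde F_n$ be independent of the chain.
\begin{itemize}
\item[(i)] Under $\Q$, $\sz(\tilde F_n(V(m)))/|\tilde F_n'(i)|$ converges a.s.\ as $m\to\infty$. The limits converge in law on $(0,\infty)^2$ as $n\to\infty$.
\item[(ii)] Fix $n$ and let $v'=v'(v)\to\infty$. Under $\P_v$, the coordinatewise ratio of $\sz(\tilde F_n(\Sigma))$ to $\sz(\tilde F_n(V(m)))$ tends to $1$ in probability as $v\to\infty$ and then $m\to\infty$, uniformly over Borel sets $K^i(v^-)\subset\Sigma\subset K^i(v')$.
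\end{itemize}
\end{lemma}

\begin{proof}
(i) Under $\Q$ we have $\Xi(m)\le\exp(m^{2/3}/2)$ for all large $m$. Then \eqref{e:osc} and (F1) give $V(m')\subset V(m)$ for $m'\ge2m$. Also $V(m)$ contains $B(i,c_0\Up(\infty))$, and $\Up(\infty)>0$. So the limit in $m$ exists in $(0,\infty)^2$.

For $n'>n$ write $\tilde F_{n'}=F\circ\tilde F_n$ with $F$ univalent on $\H$. By Lemma \ref{lem:local}, for large $n$ the sets $\tilde F_n(V(m))$ lie in $B(i,\eta)$ with high probability. On that disc $F$ multiplies sizes by $|F'(i)|(1+O(\eta))$, by Koebe distortion. So the logarithms of the limits are Cauchy in the L\'evy--Prokhorov metric.

(ii) The proof of Lemma \ref{lem:sand} and the density bound show that $V(v)\subset K^i(v^-)$ and $K^i(v')\subset V(m)$ with $\P_v$-probability tending to $1$. The sizes of $\tilde F_n(V(v))$ and $\tilde F_n(V(m))$ are close under $\Q$ by (i). They depend on $\xi$ only up to depth $v$, so they are close under $\P_v$ too.
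\end{proof}

Let $\varrho$ be the ratio of the first to the second coordinate of the final limit in (i). Define measures on $(0,\infty)^2$ by
\[
\mathbf m(\phi)=\frac1{\sqrt\pi}\,\E\int_0^\infty\phi(\varrho y,y)\frac{dy}y,\qquad
\nu(\phi)=\frac1{\sqrt\pi}\,\E\int_0^\infty\phi(\varrho y,y)\frac{dy}{y^3}.
\]

Partition time into intervals of length $\delta$ with a uniform random offset. The offset is independent of $U$ and is included in $\cF_0$. The corresponding increments $K_{s,s+\delta}$ are called \emph{blocks}. Let $S(z)$ be the block containing $z$, and let $\bar T_z$ be the time at which it ends. Set
\[
r=(\log1/\delta)^{-1/4},\qquad v=L+L^{3/4},\qquad v_1=L+\tfrac12L^{3/4},
\]
and call an excursion of $\xi$ \emph{long} if its length exceeds $v$.

\begin{lemma}\label{lem:one}
Let $z\in D_M$ and $\Imag z\ge1/L$. On an event $\mathcal A$ of probability $1-O(L^{-3/5})$,
\[
S(z)\supset K^z(L+\tfrac14L^{3/4})\supset B(z,c_0\Up(v_1)),
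\]
and if $\diam S(z)\ge1/L$, then $\xi$ has no zero at depths in $[L^{1/2},L+2L^{3/4}]$.
\end{lemma}

\begin{proof}
The first inclusion holds because the offset is uniform, and the second by Lemma \ref{lem:sand}. Let $b=C\log L$. If $\tau_b\le L-1$, then by (F2) the block $S(z)$ lies in $F_b(\tilde K)$, where $\tilde K$ is an independent copy of $K_{T_i+1}$. By Lemma \ref{lem:local}, for large $C$ we have $\diam F_b(\tilde K)\le C'\Up^{b/2}<1/L$ outside an event of probability $O(1/L)$. So we may assume that the local time at depth $L-1$ is at most $b$.

Brownian motion started at $x$ has local time at most $b$ at time $h$ with probability at most $C(b+|x|)h^{-1/2}$. By the strong Markov property, a zero in $[L^{1/2},L-L^{3/4}]$ then has probability at most $Cb^2L^{-1/4}L^{-3/8}$. By the Markov property at depth $L/2$, a zero in $[L-L^{3/4},L+2L^{3/4}]$ has probability at most $CbL^{-1/2}L^{-1/8}$.
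\end{proof}

Let $E_k(z)$ be the event that a long excursion starts at a time $t$ with $\Up_t\in[r/k,kr]$ and $\gamma[t,T_z]\subset B(z,kr)$. Call $z$ \emph{$k$-regular} if $E_k(z)$ holds and $|K^z(2L^{1/2})\setminus S(z)|\le r^2/k$.

\begin{prop}\label{prop:first}
Let $0\le\phi\in C_c((0,\infty)^2)$ and $\Lambda=r^{-2}\phi(\sz(S(z))/r)$.
\begin{itemize}
\item[(a)] $\E\Lambda\le C(1+|\xi_0(z)|)$ for small $\delta$, uniformly in $z\in D_M$ with $\Imag z\ge1/L$.
\item[(b)] If $z,t$ are fixed and $\P(T_z=t)=0$, then $\E[\Lambda1\{\bar T_z>t\}\mid\cF_t]\to\mathbf m(\phi)1\{T_z>t\}$ in $L^1$ as $\delta\downarrow0$.
\item[(c)] For fixed $z$, $\lim_{k\to\infty}\limsup_{\delta\downarrow0}\E[\Lambda;\ z\text{ is not $k$-regular}]=0$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: reduction to one excursion.} We may work on $\mathcal A$, since $r^{-2}\P(\mathcal A^c)\to0$. The probability that $\xi$ has no zero before depth $v_1$ is at most $C|\xi_0|r^2$. For fixed $z$, the increase of $A$ up to depth $v_1$ is tight under this conditioning, again by comparison with a Bessel process. As $\Lambda\ne0$ forces $\Up(v_1)\le Cr$, this case contributes $o(1)$ for fixed $z$. In the remaining case, $\Lambda\ne0$ implies that exactly one long excursion starts before depth $L^{1/2}$.

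Let $\P^\ell$ be the law that follows $\P$ up to local time $\ell$ and continues with an independent rescaled copy of $\P_v$. Put $\bP=\int_0^\infty\P^\ell d\ell$, a measure on pairs of a local time and a path; such measures are familiar from Brownian penalisation \cite{NRY09}. By the compensation formula, $r^{-2}$ times the expectation of a sum over long excursions equals
\[
r^{-2}\sqrt{2/(\pi v)}=2/\sqrt\pi+o(1)
\]
times the $\bP$-integral of the summand. We have to integrate over the event
\[
\mathcal N=\mathcal A\cap\{\tau_\ell\le L^{1/2},\ \Lambda\ne0\}.
\]
Below, $A^*$, $E^*$ and $V(m)$ refer to the copy of $\P_v$.

\emph{Step 2: the excursion starts on scale $r$.} On $\mathcal N$ we have $\Up^\ell e^{-A^*}\le Cr$, so for all $k>0$
\[
\bP(\mathcal N,\ \Up^\ell>kr)\le C\,\E_v(A^*+C-\log k)_+ .
\]
On $\mathcal N$ we also have $S(z)\subset F_\ell(E^*)$, and hence $\diam F_\ell(E^*)\ge cr$. Let $\ell_r$ be the first $\ell$ with $\Up^\ell\le c'r$, where $c'$ is so small that $\diam F_{\ell_r}(\B)<cr$. The Markov property at $\ell_r$, Lemma \ref{lem:local} and \eqref{e:mom} give
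\[
\bP(\mathcal N,\ \ell\ge\ell_r+n)\le Ce^{-cn},\qquad n\ge0 .
\]
These two bounds show that $\bP(\mathcal N)\le C$, which proves (a). Now fix $z$, and let $W=\{\Up^\ell\in[r/k,kr]\}$. Since $\Up^{\ell_r+n}/r$ is tight in $(0,\infty)$, they also show that $\bP(\mathcal N\setminus W)\to0$ as $\delta\downarrow0$ and then $k\to\infty$.

\emph{Step 3: negligible events on $W$.} Fix $k$. If the event $B_\ell$ depends only on the evolution up to local time $\ell$, then Cauchy--Schwarz gives
\[
\bP(W\cap B_\ell)\le C_k\,\P(W\cap B_\ell\text{ occurs for some }\ell)^{1/2}.
\]
So outside a set of vanishing $\bP$-measure, on $W$ the variable $\ell$ is large and $\tau_\ell\le L^{1/2}$. Then $\mathcal A$ may be assumed as well, by Step 1. Moreover $\bar T_z-t(\tau_\ell)\to0$ in measure on $W$, by \eqref{e:osc}. Put $\theta_j=t(\tau_j)$. Under $\P$ we have $\theta_j\uparrow T_z\ne t$ a.s., so the same inequality gives
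\begin{equation}\label{e:time}
\lim_{j\to\infty}\limsup_{\delta\downarrow0}\bP(W,\ \theta_j\le t<\bar T_z)=0 .
\end{equation}

Next, for $\ell\ge n$ write $F_\ell=F_{\ell-n}\circ\tilde F_n$. If an event $B$ depends only on $\tilde F_n$ and the copy of $\P_v$, then independence gives $\bP(W\cap B,\ \ell\ge n)\le C_k\operatorname{Prob}(B)$. By Lemma \ref{lem:local} we may therefore assume that $\tilde F_n(E^*)$ lies in a small disc about $i$, on which $F_{\ell-n}$ is nearly a similarity. The preimages under $F_\ell$ of $S(z)$ and of $K^z(2L^{1/2})$ are sets $\Sigma$ as in Lemma \ref{lem:shape}(ii), with $v'=L^{1/2}$. So the sizes of $S(z)$ and of $K^z(2L^{1/2})$ are both
\[
(1+o(1))\,\Up^{\ell-n}\,\sz(\tilde F_n(V(m))),
\]
in measure on $W$, as $\delta\downarrow0$, $m\to\infty$, $n\to\infty$ in this order. Also $\gamma[t(\tau_\ell),T_z]\subset\overline{F_\ell(E^*)}$ has diameter at most $C\Up^\ell/|\tilde F_n'(i)|$. With Step 2 this proves (c).

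\emph{Step 4: the limit.} Let
\[
\tilde\Lambda=r^{-2}\sum\phi\big(\Up^{\ell-n}\,\sz(\tilde F_n(V(m)))/r\big),
\]
summed over the long excursions at local times $\ell\ge j+n$. By the tightness in Lemma \ref{lem:shape}(i), the terms outside $W$ have small total expectation for large $k$. By Steps 2 and 3, the $L^1$ distance between $\Lambda1\{\bar T_z>t\}$ and $\tilde\Lambda1\{\theta_j>t\}$ tends to $0$ as $\delta\downarrow0$ and then $m,n,j\to\infty$ in turn. Finally, $\E[\tilde\Lambda\mid\cF_{\theta_j}]$ is bounded, and by \eqref{e:renewal} it converges as $\delta\downarrow0$ to
\[
\frac2{\sqrt\pi}\cdot\frac12\,\E_\Q\int_0^\infty\phi\big(y\,\sz(\tilde F_n(V(m)))\big)\frac{dy}y .
\]
By Lemma \ref{lem:shape}(i) this tends to $\mathbf m(\phi)$ as $m\to\infty$ and then $n\to\infty$. This proves (b).
\end{proof}

\section{Limit law of the modulus}

Let $\Pi_\delta$ be the point process on $[0,\infty)\times(0,\infty)^2$ that has a point $(t,\sz(S)/r)$ for each block $S$, where $t$ is the time at which $S$ ends.

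\begin{thm}\label{thm:poisson}
As $\delta\downarrow0$, $\Pi_\delta$ converges stably to a process which, given $\gamma$, is Poisson with intensity $d|K_t|\otimes\nu$. That is, for continuous compactly supported $f\ge0$ and bounded $\sigma(U)$-measurable $\zeta$,
\[
\E\big[\zeta e^{-\Pi_\delta(f)}\big]\to\E\Big[\zeta\exp\Big(-\iint(1-e^{-f})\,d|K_t|\,d\nu\Big)\Big].
\]
\end{thm}

Fix a compact set in $(0,\infty)^2$, and call a block \emph{large} if $\sz(S)/r$ lies in it. Large blocks have area at least $ar^2$ for some $a>0$. Let $N=r^{-2}|\{z\in D_M:S(z)\text{ is large}\}|$. We first exclude clustering.

\begin{lemma}\label{lem:cluster}
We have $\lim_{x\to\infty}\limsup_{\delta\downarrow0}\E[N;N>x]=0$. The probability that two distinct large blocks in $D_M$ are within distance $\eta$ of each other tends to $0$ as $\delta\downarrow0$ and then $\eta\downarrow0$.
\end{lemma}

\begin{proof}
Take $k>1/a$ and write $N=N_1+N_2$, where $N_1$ counts the $k$-regular points with $\Imag z\ge1/k$. By Proposition \ref{prop:first}(a) and (c), $\limsup_\delta\E N_2\to0$ as $k\to\infty$. Here the strip $\Imag z<1/L$ contributes only $O(r^{-2}/L)$.

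After any stopping time, the conditional probability that a long excursion starts with $\Up\in[r/k,kr]$ is at most $C_kr^2$. In particular $\P(E_k(z))\le C_kr^2$. If $|z-z'|>2kr$, the time intervals in $E_k(z)$ and $E_k(z')$ are disjoint. Since $E_k(z)\in\cF_{T_z}$, we get
\begin{equation}\label{e:far}
\P(E_k(z)\cap E_k(z'))\le C_kr^4 .
\end{equation}
Thus $\E N_1^2\le C_k$, and the first claim follows.

Now suppose that $z,z'$ are counted in $N_1$ and lie in distinct blocks, with $T_z<T_{z'}$. Regularity of $z$ gives $S(z')\not\subset K^z(2L^{1/2})$, so $T_{z'}-T_z\ge\frac12\exp(-4L^{1/2})$. Apply \eqref{e:xi} to $z'$ with $3L^{1/2}$ in place of $v$. Outside an event of probability $O(L^{-1})$, at time $T_z$ the point $z'$ has depth at most $3L^{1/2}$, and $|\xi'|\le CL^{1/3}$. The conditional probability that the current excursion of $\xi'$ is long is then at most $CL^{-1/6}$. Later excursions contribute at most $C_kr^2$. So this configuration has probability at most $C_kr^2L^{-1/6}$, whatever the distance from $z$ to $z'$.

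If $N_2\le a/2$, two large blocks within distance $\eta$ produce a set of such pairs $(z,z')$ of measure at least $a^2r^4/4$, all with $|z-z'|\le2\eta$. Use the last estimate for $|z-z'|\le2kr$, and \eqref{e:far} otherwise. The expected measure of this set is at most $C_kr^4(L^{-1/6}+\eta^2)$, and Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
We use the classical compensator method for Poisson limits \cite{Br78}. Choose $T$ and the compact set above so that their product contains the support of $f$. Take a partition $0=t_0<\dots<t_n=T$, let $\phi_i=1-e^{-f(t_i,\cdot)}$, and put
\[
X_i=\int_{D_M}1\{t_{i-1}<\bar T_z\le t_i\}\frac{\phi_i(\sz(S(z))/r)}{|S(z)|}\,dz,\qquad a_i=\nu(\phi_i)\,|K_{t_{i-1},t_i}\cap D_M| .
\]
Both are $\cF_{t_i}$-measurable, $\sum X_i\le CN$ and $\sum a_i\le C$. At most one point $z$ has $T_z=t_i$, so $\P(T_z=t_i)=0$ for a.e.\ $z$. Proposition \ref{prop:first}(a) and (b), applied to $\phi_i(x,y)/y^2$, give
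\begin{equation}\label{e:comp}
\E[X_i-a_i\mid\cF_{t_{i-1}}]\to0\quad\text{in }L^1 .
\end{equation}

Let $\bar X_i=\min(X_i,1)$ and $\mathcal E_j=\prod_{i\le j}(1-\bar X_i)e^{a_i}$, which is bounded. Let $\zeta_i=\E[\zeta\mid\cF_{t_i}]$ and $d_i=\zeta_i-\zeta_{i-1}$. Then
\[
\zeta_i\mathcal E_i-\zeta_{i-1}\mathcal E_{i-1}=\mathcal E_{i-1}\big(d_i+\zeta_{i-1}(a_i-X_i)\big)+O\big(X_i-\bar X_i+(a_i+|d_i|)(a_i+X_i)\big).
\]
Sum, take expectations, and let $\delta$ and then the mesh tend to $0$. The first term vanishes by \eqref{e:comp}. Brownian martingales and $t\mapsto|K_t|$ are continuous, so $\max_i(a_i+|d_i|)\to0$. By Lemma \ref{lem:cluster} for $D_{M+1}$ and the continuity of $\gamma$, with probability tending to $1$ at most one block contributes to each $X_i$. The error terms therefore vanish, by the first part of that lemma. Hence $\E[\zeta\mathcal E_n]\to\E\zeta$.

In the same limit $\sum a_i$ converges to a bounded $\sigma(U)$-measurable variable $a_\infty$. On $\{K_T\subset D_M\}$ this variable is the double integral in the theorem, and $\prod(1-\bar X_i)-e^{-\Pi_\delta(f)}\to0$ in probability. Replace $\zeta$ by $\zeta e^{-a_\infty}1\{K_T\subset D_M\}$ and let $M\to\infty$.
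\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}]
By the definition of $\nu$,
\[
\nu\big((x,\infty)\times(0,\infty)\big)=\frac{c_*^2}{x^2}\quad\text{with }c_*^2=\frac{\E\varrho^2}{2\sqrt\pi},\qquad\nu\big((0,\infty)\times(y,\infty)\big)=\frac1{2\sqrt\pi\,y^2}.
\]
Let $0\le\zeta\le1$ be $\sigma(U)$-measurable and vanish unless $K_{T+2}\subset D_M$. Every block ending by time $T$ has diameter at most $\omega_T(\delta)$, so Theorem \ref{thm:poisson} gives
\begin{equation}\label{e:limsup}
\limsup_{\delta\downarrow0}\E[\zeta;\ \omega_T(\delta)\le xr]\le\E\big[\zeta\exp(-c_*^2|K_T|/x^2)\big].
\end{equation}
By \eqref{e:tail} the variables $\omega_T(\delta)/r$ are tight. Hence $c_*<\infty$.

For the converse fix a small $\eps$, and use blocks of duration $\delta'=\delta^{1-3\eps}$. Suppose that $\diam K_{s,s+\delta}>xr$ for some $s\le T$. Apply Proposition \ref{prop:tail} and (F3). Outside an event of probability $C_{\eps,x}2^{-J}+o(1)$, we obtain $t\in[s-\delta^{1-\eps},s]$ and $w\in\cG_{2^{-J}xr}$ with $\Up_t(w)\ge2^{-J-1}xr$ and $u_t(w)\ge(1-\eps)L-1$.

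This grid has $O(L^{1/2})$ points. So with probability tending to $1$, Lemma \ref{lem:sand} holds at depth $v_2=(1-2\eps)L$ for all of them, and each set $K^w(v_2^-)$ lies in a single $\delta'$-block. For our $w$, this set contains both $K_{s,s+\delta}$ and $B(w,c_0\Up_t(w))$. Thus some $\delta'$-block ending before $T+o(1)$ has diameter above $xr$ and area at least $c4^{-J}x^2r^2$. By \eqref{e:tail} we may assume that its diameter is at most $2^Jr$, so its rescaled size lies in a compact set. Theorem \ref{thm:poisson} for $\delta'$ now gives
\[
\liminf_{\delta\downarrow0}\E[\zeta;\ \omega_T(\delta)\le xr]\ge\E\big[\zeta\exp(-(1-3\eps)^{-1/2}c_*^2|K_T|/x^2)\big]-C_{\eps,x}2^{-J}.
\]
Let $J\to\infty$, $\eps\downarrow0$ and $M\to\infty$. With \eqref{e:limsup} this proves the first limit.

For $\mathfrak a_T$ the analogue of \eqref{e:limsup} is proved in the same way. For the converse, choose an interval attaining $\mathfrak a_T(\delta)$ as a function of $U$. It lies in one interval of the $\delta'$-partition with probability at least $1-\delta/\delta'$. If $\mathfrak a_T(\delta)>y^2r^2$, the corresponding block has area above $y^2r^2$, and its diameter is controlled by \eqref{e:tail}. We conclude as before.
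\end{proof}

\section{Optimal almost sure modulus}

\begin{proof}[Proof of Theorem \ref{thm:test}]
We may assume $\varphi\le1$. With $\delta_k=\exp(-2^k)$, the integral converges if and only if $\sum_k2^{-k/2}\varphi(\delta_k)^{-2}<\infty$. In that case \eqref{e:tail} and Borel--Cantelli give $\omega_T(\delta_k)\le\eta\varphi(\delta_{k+1})$ eventually, for every $\eta>0$. This proves the convergent case. Assume from now on that the sum diverges.

\emph{Step 1: a sequence of trials.} Choose points $w_1,w_2,\dots$ in the square $[0,1]+i[1,2]$ with $|w_n-w_j|\ge cn^{-1/2}$ for $j<n$. Put $\rho_n=\eta n^{-1/2}$, where $\eta$ is a small absolute constant. Fix $\lambda>1$, and let $v_n$ be the least integer $v\ge n^2$ with $\varphi(e^{-v})\le\rho_n/\lambda$. Then
\[
\sum_nv_n^{-1/2}=\infty .
\]
Indeed, without the restriction $v\ge n^2$ there are $\lfloor\eta^2(\lambda\varphi(\delta_k))^{-2}\rfloor$ indices with $v_n\le2^k$, which gives divergence. A divergent series with nonincreasing terms stays divergent when its terms are truncated at $1/n$, by Cauchy condensation. The constants below do not depend on $\varphi$ or $\lambda$.

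For the point $w_n$, restart local time and the maps $\tilde F_\ell$ at the first zero of $\xi$ after $\Up$ reaches $\rho_n$. The increase of $A$ while waiting for this zero has bounded expectation. Call an excursion at local time $\ell\in[m,m+1]$ \emph{successful} if
\begin{itemize}
\item[(i)] $\tilde F_\ell(D_{C_0b})\subset\B$, and $\Up\ge c_1\rho_n$ when the excursion starts;
\item[(ii)] it is longer than $v_n$, and at relative depths $u\le v_n$ we have $\cosh\xi\le be^{u/2}$ and $A$ has increased by at most $b$.
\end{itemize}
Here $C_0$ is a large absolute constant. By \eqref{e:mom} we can choose $b$ so that (ii) has rate comparable to $v_n^{-1/2}$. By Lemma \ref{lem:local} we can then choose $m$ and $c_1$ so that (i) has probability at least $1/2$. The number $N_n$ of successful excursions has mean comparable to $v_n^{-1/2}$ and second factorial moment $O(1/v_n)$. So $\P(N_n\ge1)\asymp v_n^{-1/2}$.

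Let $c_2=c_1e^{-b}$. The event $\{N_n\ge1\}$ is contained in the event $E_n$ that $w_n$ gains depth $v_n$ while $c_2\rho_n\le\Up\le\rho_n$.

\emph{Step 2: quasi-independence.} We show that for $j<n$,
\begin{equation}\label{e:quasi}
\E[N_n1_{E_j}]\le C(v_jv_n)^{-1/2}.
\end{equation}
Let $[t_1,t_2]$ be the time interval taken by the first $v_n$ units of depth of a successful excursion of $w_n$, and let $y=Y_{t_1}(w_n)$. By (i) and Koebe distortion, $\hf_{t_1}(D_{C_0by})\subset B(w_n,C\rho_n)$, and this disc does not contain $w_j$ if $\eta$ is small. By (ii) and \eqref{e:osc}, both $\sqrt{t_2-t_1}$ and the oscillation of $U$ on $[t_1,t_2]$ are at most $Cby$. Suppose that $w_j\in H_{t_1}$. For large $C_0$, (F1) shows that $|Z(w_j)|$ changes by a factor at most $2$ on $[t_1,t_2]$. By \eqref{e:ito}, the depth of $w_j$ then changes by at most $1$, and its $A$ and $\log\cosh\xi$ by at most $2$.

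Let $\sigma$ be the first time that $\Up(w_j)\le e^3\rho_j$, and start $\psi$ for $w_j$ at $\sigma$ with $\mu=v_j^{-1/2}$. Let $\Theta=\min(\psi\Up/\rho_j,c_2/2)$, stopped when it reaches $c_2/2$ and otherwise extended by $0$ after $T_{w_j}$. This is a bounded supermartingale which reaches $c_2/2$ on $E_j$, and $\E\Theta_\sigma\le C\mu$.

If $t_1\ge\sigma$, the bounds just obtained give $\Theta_{t_2}\le C\Theta_{t_1}$. If $t_1<\sigma$, then $\Up_{t_2}(w_j)\ge e\rho_j$, and \eqref{e:gain} applies at time $t_2$ without the term $|\xi_0|$. In both cases
\[
\P(E_j\mid\cF_{t_2})\le C\big(\mu+\Theta_{t_1}1\{t_1\ge\sigma\}\big).
\]
Now apply the compensation formula to the excursions of $w_n$, and optional stopping at each local time $\ell\in[m,m+1]$. This gives $\E[N_n1_{E_j}]\le Cv_n^{-1/2}(\mu+\E\Theta_\sigma)$, which is \eqref{e:quasi}.

\emph{Step 3: conclusion.} By the Kochen--Stone lemma, infinitely many $E_n$ occur with probability at least an absolute constant $c_3>0$. On $E_n$ we have $\Up(v_n)\ge c_2\rho_n$, since $dA\le2\,du$ makes the depth positive when $\Up=\rho_n$. By Lemma \ref{lem:sand} and Borel--Cantelli, for all large such $n$ the disc $B(w_n,c_0c_2\rho_n)$ lies in an increment of duration $e^{-v_n}$. Recall that $\rho_n\ge\lambda\varphi(e^{-v_n})$, with $\lambda$ arbitrary. So if $\mathcal S\subset\H$ is a compact neighbourhood of the square, then with probability at least $c_3$
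\begin{equation}\label{e:div}
\limsup_{\delta\downarrow0}\frac1{\varphi(\delta)}\sup_s\diam(K_{s,s+\delta}\cap\mathcal S)=\infty .
\end{equation}

Choose $h$ with $\P(\mathcal S\subset K_h)\ge1-c_3/2$. The event that $\mathcal S\subset K_h$ and \eqref{e:div} holds depends only on $U|_{[0,h]}$, and has probability at least $c_3/2$. Split $[0,T]$ into $n$ intervals $[t_i,t_{i+1}]$ of length $\theta^2h$, where $\theta\le1$. Apply this fact to the $n$ independent rescaled chains and the function $\varphi(\theta^2\,\cdot)$, whose integral also diverges. The maps $\hf_{t_i}(\theta\,\cdot)$ are bi-Lipschitz on $\mathcal S$. Hence $\limsup\omega_T/\varphi=\infty$ with probability at least $1-(1-c_3/2)^n$. Let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Only the first claim is not contained in Theorem \ref{thm:test}. Let $F=\{\liminf\omega_T(\delta)/r>x\}$ with $x>0$. Then $\P(F,\ \omega_T(\delta)\le xr)\to0$. By Theorem \ref{thm:law} the limit is $\E[\exp(-c_*^2|K_T|/x^2);F]$, so $\P(F)=0$.
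\end{proof}

\section{Further discussion}

{\bf The constant $c_*$.} The proof gives $c_*^2=\E\varrho^2/(2\sqrt\pi)$, where $\varrho^2$ is the ratio of squared diameter to area for a limiting bubble. The isodiametric inequality yields $c_*^2\ge2\pi^{-3/2}$. We do not know the value of $c_*$.

\medskip\noindent
{\bf Lower functions.} Theorem \ref{thm:law} suggests that the almost sure lower envelope of $\omega_T(\delta)$ has order $(\log1/\delta)^{-1/4}(\log\log\log1/\delta)^{-1/2}$. We have not proved this. Our argument gives no rate of convergence in Theorem \ref{thm:poisson}.

\medskip\noindent
{\bf The case $\kappa=4$.} The uniformizing map of SLE$_4$ has modulus $(\log1/\delta)^{-1/3+o(1)}$ \cite{KMS21}. It is natural to expect a Fr\'echet law there too, with Minkowski content in the role of area. Lemma \ref{lem:super} is specific to $\kappa=8$, and we leave this question open.

\end{document}
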